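\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\tH}{\widetilde H}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{On the completed homology of $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
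The completed Borel--Moore homology of a $p$-adic congruence tower in
$\SL_n(\Z)$ begins in degree $n-1$, where it is a completion of the
Steinberg module. Calegari and Emerton conjectured that its codimension
exceeds $\lfloor (n-1)^2/4\rfloor$ when $n\ge4$. We prove this modulo
$p$-power torsion for every $n$, every $p$ and every tame level. For
$p=2,3$ and tame level one we prove it integrally. For these two primes we
also obtain the whole Calegari--Emerton conjecture for $\SL_3(\Z)$, and
sublinear growth of the mod $p$ homology of the tower in degree $n-1$ for
all $n\ge3$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix $n\ge3$, a prime $p$, and a positive integer $N$ prime to $p$. Let
$\Gamma_r$ be the principal congruence subgroup of level $Np^r$ in
$\SL_n(\Z)$, and let $Y_r$ be its locally symmetric space. The completed
homology groups
\[
\tH_j=\varprojlim_r H_j(Y_r,\Z_p),\qquad
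\tH^{\BM}_j=\varprojlim_r H^{\BM}_j(Y_r,\Z_p)
\]
are finitely generated modules over the Iwasawa algebra of $\SL_n(\Z_p)$.
Put $q_0=\lfloor n^2/4\rfloor$ and $l_0=\lfloor(n-1)/2\rfloor$, so that
$\dim Y_r=2q_0+l_0$. Calegari and Emerton \cite{CE2} conjectured the
following about both $\tH_j$ and $\tH_j^{\BM}$:
\begin{quote}
For $j<q_0$ the codimension is greater than $q_0+l_0-j$. For $j=q_0$ the
codimension is $l_0$ and there is no $p$-torsion. For $j>q_0$ the module
is zero.
\end{quote}
The first Borel--Moore group that does not vanish is
\[
M_n=\tH^{\BM}_{n-1},
\]
the module of completed modular symbols. In this degree
$q_0+l_0-j=\lfloor(n-1)^2/4\rfloor$. Thus the conjecture predicts that
$\codim M_n\ge c_n$, where
\[
c_3=1,\qquad c_n=\lfloor(n-1)^2/4\rfloor+1\quad(n\ge4).
\]
We prove:

\begin{theorem}\label{main} Let $n\ge3$.

(1) For all $p$ and $N$, the quotient of $M_n$ by its $p$-power torsion
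has codimension at least $c_n$.

(2) If $p\in\{2,3\}$ and $N=1$, then $M_n$ has codimension at least $c_n$.
So does $M_n/pM_n$, as a module over the mod $p$ Iwasawa algebra.
\end{theorem}

Write $\nu=n(n-1)/2$ for the virtual cohomological dimension of
$\SL_n(\Z)$, and $b_j(r)=\dim H_j(\Gamma_r,\F_p)$. The index of $\Gamma_r$
grows like $p^{(n^2-1)r}$.

\begin{corollary}\label{cor} Let $p\in\{2,3\}$ and $N=1$.

(1) For $n=3$ the Calegari--Emerton conjecture holds in full. Moreover
$b_2(r)\asymp b_3(r)\asymp p^{7r}$.

(2) For $n\ge4$ we have $b_{n-1}(r)=O(p^{(n^2-n)r})$ and
$b_\nu(r)=O(p^{(n^2-1-c_n)r})$.

(3) For $n\ge4$ we have $\tH_\nu=\tH_{\nu-1}=0$. In particular, when $n=4$,
$\tH_j=0$ for all $j>q_0$.
\end{corollary}

Calegari and Emerton showed that all these modules have codimension at
least $1$; see \cite{CE1,CE2}. This is the case $n=3$ of
Theorem~\ref{main}(1), and we use it as an input. Large parts of their
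conjecture have been proved for Shimura varieties by Scholze \cite{Sch} and
by Hansen and Johansson \cite{HJ}, but $Y_r$ is not a Shimura variety. For
$\SL_3$ the point at issue in Corollary~\ref{cor}(1) is the absence of
$p$-torsion.

Ab\'ert, Bergeron, Fr\k{a}czyk and Gaboriau \cite{ABFG} proved that the
mod $p$ Betti numbers of $\SL_n(\Z)$ grow sublinearly in degrees
$j\le n-2$, for every $p$ and along every Farber sequence. Their range comes
from the connectivity of the Tits building. Corollary~\ref{cor} reaches the
next degree, for the $2$-adic and $3$-adic towers. For $n=3$ it shows that
the normalized mod $p$ Betti numbers of these towers, which converge by
\cite{BLLS}, tend to the $L^2$-Betti numbers in every degree.

We do not prove the conjecture in all degrees when $n\ge4$. Nor do we say
anything about the $p$-power torsion of $M_n$ when $p\ge5$ or $N>1$.

The proof has three parts.

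(A) A modular symbol on $n$ vectors factors through the symbol on any three
of them. Since $M_3$ is torsion, each triple gives a polynomial equation on
the characteristic variety of the module generated by the symbol. The
equation involves only one principal $3\times3$ block of a matrix.

(B) We know nothing about these equations except that they are nonzero. At a
generic point, consider the pairs $\{i,j\}$ for which the entries $(i,j)$
and $(j,i)$ both belong to a transcendence basis. After a suitable change
of the symbol, these pairs form a graph with essentially no triangles.
Mantel's theorem bounds its number of edges by $\lfloor n^2/4\rfloor=q_0$.
An argument with four vectors excludes the case of equality.

(C) To work integrally we need $M_3/pM_3$ to be torsion. For $p=2$ this
comes from an explicit octahedron of modular symbols. For $p=3$ it comes from
a calculation in the Steinberg module of $\F_3^3$.

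Sections~\ref{prelim} and~\ref{blocks} contain (A), Sections~\ref{four}
and~\ref{general} contain (B), and Sections~\ref{two} and~\ref{three}
contain (C). The corollary is proved in Section~\ref{conseq}.

\section{Modular symbols and Iwasawa algebras}\label{prelim}

Let $St_n$ be the integral Steinberg module of $\Q^n$. It is generated by
the modular symbols $[v_1,\dots,v_n]$, where the $v_i$ are nonzero vectors.
These are alternating, are unchanged when a vector is rescaled, vanish when
the vectors are dependent, and satisfy
\begin{equation}\label{bdry}
\sum_{i=0}^n(-1)^i[v_0,\dots,\widehat{v_i},\dots,v_n]=0.
\end{equation}

\begin{definition}
A \emph{frame} is an ordered basis $e=(e_1,\dots,e_n)$ of $\Z^n$. Its symbol
is $[e]=[e_1,\dots,e_n]$. For $i\ne j$, its two \emph{$\{i,j\}$-neighbors}
are the frames $e'$ and $e''$ obtained by replacing $e_i$, respectively
$e_j$, with $e_i+e_j$.
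\end{definition}

By Ash and Rudolph \cite{AR}, the symbols of frames generate $St_n$. By
\eqref{bdry},
\begin{equation}\label{manin}
[e]=[e']+[e''].
\end{equation}

Let $G=\SL_n(\Z_p)$. Put $q=p$ if $p$ is odd and $q=4$ if $p=2$. Let $K$ be
the subgroup of level $q$ in $G$, and let $\Gamma$ be the subgroup of level
$Nq$ in $\SL_n(\Z)$. Then $\Gamma$ is torsion-free and dense in $K$. Set
\[
\Lambda=\Z_p[[K]],\qquad \Omega=\F_p[[K]],\qquad
\fg=\mathfrak{sl}_n(\F_p).
\]
By Borel and Serre \cite{BS}, when $\Gamma_r\subset\Gamma$ we have
\[
H_{n-1}^{\BM}(Y_r,\Z)\cong H^\nu(\Gamma_r,\Z)\cong (St_n)_{\Gamma_r},
\]
and $H_j^{\BM}(Y_r,\Z)=0$ for $j<n-1$. Therefore
\[
M_n=\Lambda\otimes_{\Z\Gamma}St_n .
\]
We use the notation $[e]$ also for the image of a symbol in $M_n$, or in a
quotient of $M_n$.

We need some standard facts about Iwasawa algebras, for which see
\cite{AB1,Ven}. The rings $\Lambda$ and $\Omega$ are Auslander regular
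domains. The \emph{codimension} of a finitely generated module $X$ over
either ring $R$ is the least $i$ with $\Ext^i_R(X,R)\ne0$. The middle term
of a short exact sequence has the smaller of the codimensions of the outer
terms.

Filter $\Omega$ by the powers of its maximal ideal $\fm$. Then
$\gr\Omega=\Sym\fg$, and $g-1$ has symbol $E\bmod p$ when $g=1+qE$. A finitely
generated $\Omega$-module $X$ has a \emph{characteristic variety}
$\Ch X\subset\fg^*=\operatorname{Spec}\Sym\fg$, which is the support of
$\gr X$. It has the following properties.

\noindent$\bullet$ The codimension of $X$ is the codimension of $\Ch X$.
The rank of $X$ is the rank of $\gr X$.

\noindent$\bullet$ If $X'\subset X$, then $\Ch X=\Ch X'\cup\Ch(X/X')$.

\noindent$\bullet$ If $x\in X$ and $\lambda x=0$, then the symbol of
$\lambda$ vanishes on $\Ch(\Omega x)$.

\noindent$\bullet$ The coinvariants of $X$ under the subgroup of level
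$p^r$ have dimension $\asymp p^{r\dim\Ch X}$; see \cite[\S2]{EP}.

\begin{lemma}\label{modp}
If $M$ is a finitely generated $\Lambda$-module, then
$\codim_\Lambda M\ge\codim_\Omega M/pM$.
\end{lemma}

\begin{proof}
If $M$ has no $p$-torsion, then $\Ext^i_\Lambda(M,\Lambda)/p$ embeds in
$\Ext^i_\Omega(M/pM,\Omega)$, and Nakayama's lemma applies. In general this
takes care of $M/M[p^\infty]$. For large $k$ the module $M[p^\infty]$ embeds
in $M/p^kM$, so it has a finite filtration by subquotients of $M/pM$. The
codimension of an $\Omega$-module goes up by one when it is viewed over
$\Lambda$.
\end{proof}

If $H$ is any torsion-free pro-$p$ closed subgroup of $G$, then $\F_p[[H]]$
is a noetherian domain \cite[Theorem C]{AB2}, and so it has a skew field of
fractions. Let $X$ be a finitely generated $\F_p[[G]]$-module. For open $H$
of this kind, the rank of $X$ over $\F_p[[H]]$ is proportional to $[G:H]$.
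The set of torsion elements of $X$ does not depend on $H$, and hence is
stable under $G$.

Finally, we use two results from \cite[\S1]{CE2}; see also \cite{CE1}.

\begin{theorem}[Calegari--Emerton]\label{known} Let $n\ge3$.

(1) All the $\tH_j$ and $\tH^{\BM}_j$ are torsion $\Lambda$-modules.

(2) There is a spectral sequence
$\Ext^a_\Lambda(\tH^{\BM}_{n-1+b},\Lambda)\Rightarrow\tH_{\nu-a-b}$. The
same holds over $\Omega$, with coefficients in $\F_p$.
\end{theorem}

\section{Blocks}\label{blocks}

Given a frame $e$ with dual basis $e_i^*$, let $E_{ij}$ be the reduction
mod $p$ of the endomorphism $e_i\otimes e_j^*$. For $T\subset\{1,\dots,n\}$,
let $\fg_T\subset\fg$ consist of the elements of trace zero in the span of
the $E_{ij}$ with $i,j\in T$. Let $K_T\subset K$ consist of the elements that
preserve the span of the $e_i$ with $i\in T$ and fix the other $e_i$. Both
depend on $e$. The inclusion of $\F_p[[K_T]]$ in $\Omega$ induces the
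inclusion of $\Sym\fg_T$ in $\Sym\fg$.

\begin{definition}
A quotient $X$ of the $\Omega$-module $M_n/pM_n$ is \emph{blockwise torsion}
if, for every frame $e$ and every $T$ with three elements, some nonzero
element of $\F_p[[K_T]]$ kills $[e]\in X$.
\end{definition}

\begin{lemma}\label{blocktors}
(1) Let $M_n'=M_n/M_n[p^\infty]$. Then $M_n'/pM_n'$ is blockwise torsion.

(2) If $M_3/pM_3$ is a torsion module over the mod $p$ Iwasawa algebra, then
$M_n/pM_n$ is blockwise torsion.
\end{lemma}

\begin{proof}
Since $\GL_n(\Z)$ normalizes $\Gamma$ and $K$, we may take $e$ to be the
standard frame and $T=\{1,2,3\}$. There is an $\SL_3(\Z)$-equivariant map
\[
St_3\to St_n,\qquad [v_1,v_2,v_3]\mapsto[v_1,v_2,v_3,e_4,\dots,e_n].
\]
It is a case of the composition of symbols in \cite{Ash}, or of the product
in the Steinberg monoid of \cite{MNP}. It induces a $\Z_p[[K_T]]$-linear map
$M_3\to M_n$ whose image contains $[e]$. This proves (2).

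By Theorem~\ref{known}(1), it also shows that $\lambda[e]=0$ in $M_n$ for some
nonzero $\lambda\in\Z_p[[K_T]]$. Write $\lambda=p^a\lambda_0$ with
$\lambda_0$ not divisible by $p$. Then $\lambda_0[e]=0$ in $M_n'$, which
proves (1).
\end{proof}

From here to the end of Section~\ref{general}, let $X$ be a nonzero blockwise
torsion module. Fix an irreducible component of $\Ch X$, with function field
$F$. We view its generic point as a linear map $\xi\colon\fg\to F$. For a
subspace $V\subset\fg$, let $d(V)$ be the transcendence degree over $\F_p$ of
the field generated by $\xi(V)$. The dimension of the component is $d(\fg)$.

\begin{definition}
A frame $e$ \emph{supports} $\xi$ if $\xi\in\Ch(\Omega[e])$.
\end{definition}

\begin{lemma}\label{support}
(1) Some frame supports $\xi$.

(2) If $e$ supports $\xi$ and $i\ne j$, then at least one of the
$\{i,j\}$-neighbors of $e$ supports $\xi$.

(3) If $e$ supports $\xi$ and $|T|=3$, then a nonzero element of
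$\Sym\fg_T$ vanishes at $\xi$. In other words, $d(\fg_T)\le7$.
\end{lemma}

\begin{proof}
The module $X$ is a finite sum of modules $\Omega[e]$, which gives (1). By
\eqref{manin}, $\Omega[e]\subset\Omega[e']+\Omega[e'']$, which gives (2). For
(3), take the symbol of a nonzero element of $\F_p[[K_T]]$ that kills $[e]$.
\end{proof}

\section{Four vectors}\label{four}

The following fact of linear algebra is well known.

\begin{lemma}\label{lld}
Let $A,B$ be linearly independent endomorphisms of a finite-dimensional
vector space over an infinite field. If $Av\wedge Bv=0$ for all $v$, then $A$
and $B$ have rank one and have the same image.
\end{lemma}

\begin{proof}
Suppose $A$ has rank at least $2$. Choose $v$ with $Av\ne0$, and write
$Bv=cAv$. If $Av'$ is independent of $Av$, the hypothesis for $v'$ and $v+v'$
gives $Bv'=cAv'$. Such $v'$ span the space, so $B=cA$, a contradiction. Hence
$A$, and likewise $B$, has rank one. To compare their images, take a vector
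that lies in neither kernel.
\end{proof}

\begin{lemma}\label{quad}
If $e$ supports $\xi$ and $|Q|=4$, then $d(\fg_Q)\le12$.
\end{lemma}

\begin{proof}
Let $\mathfrak q$ be the kernel of $\Sym\fg_Q\to F$. It is a prime of height
$15-d(\fg_Q)$. Let $L\subset\fg_Q\otimes\overline F$ be the span of the
differentials at $\xi$ of the elements of $\mathfrak q$. The local ring at
$\mathfrak q$ is regular, so $\dim L\le15-d(\fg_Q)$. We show that
$\dim L\ge3$. We regard the elements of $L$ as $4\times4$ matrices.

Passing to an $\{i,j\}$-neighbor with $i,j\in Q$ does not change $\fg_Q$.
Take $e$, or such a neighbor that supports $\xi$, and let $T\subset Q$ have
three elements. By Lemma~\ref{support}(3) there is a nonzero
$f\in\mathfrak q\cap\Sym\fg_T$. Choose one of least degree. It is not a $p$-th
power, since $\mathfrak q$ is prime. So one of its partial derivatives is
nonzero, and by minimality this derivative does not vanish at $\xi$. Hence $L$
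contains a nonzero element of $\fg_T\otimes\overline F$. This matrix kills the
frame vector indexed by $Q\setminus T$, and its transpose kills the
corresponding dual vector.

Both $\{i,j\}$-neighbors contain $e_i+e_j$, and both of their dual bases
contain $\pm(e_i^*-e_j^*)$. By Lemma~\ref{support}(2), we conclude that each
vector $e_i$ or $e_i+e_j$, with $i\ne j$ in $Q$, is killed by some nonzero
element of $L$. The same holds for the transposes and the covectors $e_i^*$
and $e_i^*-e_j^*$.

In particular $\dim L\ge2$. Suppose that $A,B$ is a basis of $L$. The quadratic
map $v\mapsto Av\wedge Bv$ vanishes at all $e_i$ and $e_i+e_j$, so it is zero.
By Lemma~\ref{lld}, $A$ and $B$ have rank one and the same image. The same
reasoning for the transposes shows that they have the same kernel. Then they
are proportional, a contradiction.
\end{proof}

\section{General $n$}\label{general}

Mantel's theorem \cite[Chapter VI]{Bol} says that a graph on $n$ vertices with
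no triangles has at most $\lfloor n^2/4\rfloor$ edges. Equality holds only for
the complete bipartite graph with parts of sizes $\lfloor n/2\rfloor$ and
$\lceil n/2\rceil$. We need a small extension.

\begin{lemma}\label{mantel}
Let $\mathcal G$ be a graph on $n\ge4$ vertices in which every triangle is a
connected component. Then $\mathcal G$ has at most $\lfloor n^2/4\rfloor$
edges, and if equality holds it contains a cycle of length four.
\end{lemma}

\begin{proof}
If there are no triangles, apply Mantel's theorem. If there are $k\ge1$, the
number of edges is at most $3k+\lfloor(n-3k)^2/4\rfloor$. Here $2n-3k\ge5$, so
\[
\lfloor n^2/4\rfloor-\lfloor(n-3k)^2/4\rfloor
\ge\frac{3k(2n-3k)-1}{4}\ge\frac{15k-1}4>3k. \qedhere
\]
\end{proof}

\begin{theorem}\label{codim}
A blockwise torsion module has codimension at least $c_n$.
\end{theorem}

\begin{proof}
For $n=3$ this is Lemma~\ref{support}(3). Let $n\ge4$. For a frame $e$, let
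$\ft_e\subset\fg$ be the space of diagonal matrices. Among the frames that
support $\xi$, choose $e$ with $d(\ft_e)$ as large as possible.

Let $F_0$ be the field generated by $\xi(\ft_e)$, and put
$\xi_{ij}=\xi(E_{ij})$ for $i\ne j$. Choose a transcendence basis of $F$ over
$F_0$ from among the $\xi_{ij}$. For $i<j$, let $m_{ij}\in\{0,1,2\}$ count how
many of the positions $(i,j)$, $(j,i)$ were chosen. Then
\begin{equation}\label{count}
d(\fg)=d(\ft_e)+\sum_{i<j}m_{ij}.
\end{equation}
Let $\mathcal G$ be the graph on $\{1,\dots,n\}$ whose edges are the pairs with
$m_{ij}=2$. We claim that every triangle of $\mathcal G$ is a connected
component.

For any frame, identify the diagonal matrices with
$\ft=\{t\in\F_p^n:\sum t_k=0\}$. Let $\alpha_{ij}\in\ft^*$ be given by
$\alpha_{ij}(t)=t_i-t_j$. The restriction of $\xi$ to $\ft_e$ is an $F$-point
$h$ of $\ft^*$. Let $Z$ be its Zariski closure over $\F_p$, so that
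$\dim Z=d(\ft_e)$.

If $e_i$ is replaced with $e_i+e_j$, then $E_{ii}$ becomes $E_{ii}+E_{ji}$ and
$E_{jj}$ becomes $E_{jj}-E_{ji}$. So $h$ becomes $h+\xi_{ji}\alpha_{ij}$. For
the other neighbor it becomes $h-\xi_{ij}\alpha_{ij}$. Suppose now that
$\{i,j\}$ is an edge. Then $\xi_{ij}$ and $\xi_{ji}$ are both transcendental
over $F_0$. Hence, for either neighbor, the closure of the new point is the
closure of $Z+\mathbb A^1\alpha_{ij}$, which is irreducible and contains $Z$.
One of the neighbors supports $\xi$, so by the choice of $e$ this closure has
dimension at most $\dim Z$. It therefore equals $Z$. We have shown that $Z$ is
stable under translation by the span of the $\alpha_{ij}$, as $\{i,j\}$ runs
over the edges.

Let $T=\{i,j,k\}$ be a triangle, and suppose that $\{i,l\}$ is an edge with
$l\notin T$. On $\ft_T=\ft_e\cap\fg_T$, the forms $\alpha_{il}$, $\alpha_{ij}$,
$\alpha_{ik}$ restrict to $t_i$, $t_i-t_j$, $t_i-t_k$. These span $\ft_T^*$ in
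every characteristic. So $Z$ projects onto $\ft_T^*$, and $d(\ft_T)=2$. The six
off-diagonal entries indexed by $T$ are algebraically independent over $F_0$.
Thus $d(\fg_T)=8$, contrary to Lemma~\ref{support}(3). This proves the claim.

By \eqref{count} and Lemma~\ref{mantel},
\begin{equation}\label{ineq}
d(\fg)\le (n-1)+\binom n2+\lfloor n^2/4\rfloor .
\end{equation}
Suppose equality holds. Then $d(\ft_e)=n-1$, every $m_{ij}$ is at least $1$,
and $\mathcal G$ contains a cycle on a set $Q$ of four vertices. This gives
$d(\fg_Q)\ge3+4\cdot2+2=13$, contrary to Lemma~\ref{quad}. So \eqref{ineq} is
strict, and
\[
n^2-1-d(\fg)>\binom n2-\lfloor n^2/4\rfloor=\lfloor(n-1)^2/4\rfloor.
\qedhere
\]
\end{proof}

Theorem~\ref{main}(1) follows from Theorem~\ref{codim} and
Lemmas~\ref{blocktors}(1) and~\ref{modp}. In the same way,
Theorem~\ref{main}(2) will follow once we know that $M_3/pM_3$ is torsion for
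$p=2,3$ and $N=1$. So in the next two sections $n=3$, $N=1$, the $e_i$ are the
standard basis, and
\[
X=M_3/pM_3=\F_p[[G]]\otimes_{\Z[\SL_3(\Z)]}St_3 .
\]

\section{The case $n=3$, $p=2$}\label{two}

Let $H\subset G$ be the open pro-$2$ subgroup of matrices that are upper
unitriangular mod $4$.

\begin{lemma}
$H$ is torsion-free.
\end{lemma}

\begin{proof}
Let $1+A\in H$ have square $1$, so that $A^2=-2A$. Mod $4$ this gives
$2A_{12}\equiv2A_{23}\equiv0$ and $2A_{13}\equiv A_{12}A_{23}\equiv0$. So
$A=-2P$ with $P$ integral and idempotent. Since $P$ is nilpotent mod $2$, it is
zero.
\end{proof}

\begin{theorem}\label{p2}
For $p=2$ the module $X$ is torsion.
\end{theorem}

\begin{proof}
Put $s=[e_1,e_2,e_3]$ and $s'=[e_1+2e_2,e_2,e_3]$. As $s$ generates $X$ over
$\F_2[[G]]$, it is enough to show that $s$ is torsion over $\F_2[[H]]$. We find
two relations between $s$ and $s'$. Signs of symbols play no role mod $2$.

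Let $H_0=H\cap\SL_2(\Z_2)$, where $\SL_2$ is the upper left block. It contains
\[
t=\begin{bmatrix}1&1\\0&1\end{bmatrix},\qquad
u=\begin{bmatrix}-3&1\\-4&1\end{bmatrix}.
\]
Both send $e_2$ to $e_1+e_2$. The first fixes $e_1$, and the second negates
$e_1+2e_2$. By \eqref{bdry},
\begin{equation}\label{rel1}
(1+t)s=[e_2,e_1+e_2,e_3]=(1+u)s'.
\end{equation}

Next, define vectors $a_i$ and $b_i=a_i+a_{i+1}$ for $i\in\Z/4$, and vectors
$c,c'$, as the columns of
\[
(a_i)=\begin{bmatrix}0&0&1&1\\0&1&2&1\\1&-1&-3&-1\end{bmatrix},\quad
(b_i)=\begin{bmatrix}0&1&2&1\\1&3&3&1\\0&-4&-4&0\end{bmatrix},\quad
(c,c')=\begin{bmatrix}1&1\\0&2\\0&-4\end{bmatrix}.
\]
The eight triples $(c,a_i,a_{i+1})$ and $(c',a_i,a_{i+1})$ are frames, and they
are the faces of an octahedron. Summing \eqref{bdry} over the four tuples
$(c,c',a_i,a_{i+1})$ shows that their symbols add up to zero. Split each of them
by \eqref{manin}. We obtain
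\[
\sum_i\big([c,b_i,a_i]+[c,b_i,a_{i+1}]\big)
=\sum_i\big([c',b_i,a_i]+[c',b_i,a_{i+1}]\big).
\]
In each term $[\,\cdot\,,b,a]$, change the signs of $b$ and $a$ so that
$b\equiv(*,1,0)$ and $a\equiv(*,*,1)$ mod $4$. The matrix $g=(c,b,a)$ is then
unitriangular mod $4$ and has determinant $\pm1$. So it lies in
$H\cap\SL_3(\Z)$, and $gs=[c,b,a]$. Likewise, for one choice of sign, the matrix
$g=(\pm c'-2b,b,a)$ lies in $H\cap\SL_3(\Z)$, and $gs'=[c',b,a]$. Thus
\begin{equation}\label{rel2}
\lambda s=\lambda's',
\end{equation}
where $\lambda$ and $\lambda'$ are each sums of eight elements of $H$. The terms
of $\lambda$ that lie in $H_0$ are the two with $a=a_1$, namely $1$ and $t$. No
term of $\lambda'$ lies in $H_0$, because each sends $e_1+2e_2$ to $\pm c'$, which
is not in the span of $e_1,e_2$.

Since $\F_2[[H_0]]$ is an Ore domain, it has nonzero elements $\alpha,\beta$ with
$(1+t)\alpha=(1+u)\beta$. Extend scalars to the skew field of $\F_2[[H]]$. Then
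\eqref{rel1} gives $s'=\beta\alpha^{-1}s$, and \eqref{rel2} gives
\[
(\lambda\alpha+\lambda'\beta)\,\alpha^{-1}s=0 .
\]
It remains to see that $\lambda\alpha+\lambda'\beta\ne0$. Choose an open subgroup
$H'$ of $H$ that contains $H_0$ and none of the other fourteen terms. In the
decomposition of $\F_2[[H]]$ according to the cosets $gH'$, the component of
$\lambda\alpha+\lambda'\beta$ on $H'$ is $(1+t)\alpha$, which is not zero.
\end{proof}

\section{The case $n=3$, $p=3$}\label{three}

We show that the rank of $X$ over $\Omega$ is divisible by $3$ and is at most $1$.

\begin{lemma}\label{div}
The rank of $X$ over $\Omega$ is divisible by $3$.
\end{lemma}

\begin{proof}
We have $[G:K]=5616$. So it suffices to find a torsion-free open pro-$3$ subgroup
of index $1872=5616/3$.

The group $I$ of matrices that are upper unitriangular mod $3$ has index $208$.
The map $g\mapsto(g_{12},g_{23},g_{31}/3)$ is a homomorphism from $I$ onto
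$\F_3^3$. Let $H$ be the inverse image of the line spanned by $(1,1,1)$. Its index
in $G$ is $1872$.

Let $\pi^3=3$ and $g\in H$. Conjugating by a diagonal matrix, we may multiply the
$(i,j)$ entry of $g-1$ by $\pi^{j-i}$. The result is $\pi(\epsilon C+\pi A)$, where
$\epsilon\in\{0,\pm1\}$, $C$ is a cyclic permutation matrix, and $A$ is integral.
So the eigenvalues of $g-1$ all have valuation $1/3$, or all have valuation at
least $2/3$. If $g$ had order $3$, one of them would have valuation $1/2$. Hence $H$
is torsion-free.
\end{proof}

Let $\mathcal F$ be the Steinberg module of $\F_3^3$ with coefficients in $\F_3$.
By Lee and Szczarba \cite{LS}, reduction of frames mod $3$ identifies $X/\fm X$
with $\mathcal F$. We identify $\mathcal F$ with the space of functions
$f\colon\F_3^3\to\F_3$ by
\[
f\longleftrightarrow\sum_{x,y,z}f(x,y,z)\,[e_1,b,a],\qquad
b=(x,1,0),\quad a=(z,y,1).
\]

\begin{definition}
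Let $P\subset\F_3^3$ be a plane, let $v_0\in P$ be nonzero, and let $c\notin P$. For
a $3\times3$ matrix $\xi$ over an extension of $\F_3$, set
\[
\theta_{P,v_0,c}(\xi)=\sum_v\det(c,v,\xi v)\,[v_0,v,c],
\]
where $v$ runs over the four nonzero vectors of $P$ up to sign.
\end{definition}

\begin{lemma}\label{theta}
For any $\xi$, the rank of $X$ over $\Omega$ is at most $27$ minus the dimension of
the span of the $\theta_{P,v_0,c}(\xi)$.
\end{lemma}

\begin{proof}
The modular curve of level $3$ has genus zero and four cusps. So there are primitive
vectors $v_1,\dots,v_4\in\Z^2$, reducing to the four lines mod $3$, such that the maps
$\gamma_i(u)=u+3\det(v_i,u)v_i$ satisfy $\gamma_1\gamma_2\gamma_3\gamma_4=1$. View
$St_2$ as the divisors of degree zero on $\mathbb P^1(\Q)$. Since $\gamma_i$ fixes
$v_i$, for any $v_0$ the sum
\[
\sum_{i=1}^4\gamma_1\cdots\gamma_{i-1}(\gamma_i-1)[v_0,v_i]
\]
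telescopes to zero.

Lift $P$ and $c$ to a decomposition of $\Z^3$, and append the lift of $c$ to each
symbol. This is a relation in $X$. Its term of degree one in $\gr X$ is
$\sum_vE_v\otimes[v_0,v,c]$ up to sign, where $E_v(u)=\det(c,v,u)v$. So $\gr X$ is a
quotient of $\Sym\fg\otimes\mathcal F$ in which all these elements vanish. Its rank is
at most the dimension of its fiber at the point
$E\mapsto\operatorname{tr}(\xi E)$ of $\fg^*$. Finally,
$\operatorname{tr}(\xi E_v)=\det(c,v,\xi v)$.
\end{proof}

\begin{theorem}\label{p3}
For $p=3$ the module $X$ is torsion.
\end{theorem}

\begin{proof}
Take $\xi=\xi_0+\tau^{-1}E_{13}$, where $\xi_0=E_{21}+E_{32}$ and $\tau$ is an
indeterminate. Let $W\subset\mathcal F$ be spanned by all the $\theta(E_{13})$, together
with those $\theta(\xi_0)$ for which $\theta(E_{13})=0$. Clearing denominators and
setting $\tau=0$ shows that the $\theta(\xi)$ span a space of dimension at least
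$\dim W$. By Lemmas~\ref{div} and~\ref{theta}, it suffices to prove that
$\dim\mathcal F/W\le1$.

Put $w=z-xy$. The pair $(x,w)$ records the plane $\langle b,a\rangle$. We use four
families of elements of $W$.

(i) Take $P=\langle e_1,a\rangle$, $v_0=e_1$, $c=b$. Since $\det(b,a,e_1)=1$, the
elements $\theta(E_{13})$ give every function of $(x,y)$.

(ii) Take $P=\langle e_1,(0,y_0,1)\rangle$, $v_0=e_1$, $c=(z_1,y_1,1)$, with
$y_0\ne y_1$. Up to sign, $\theta(E_{13})$ is the sum of $[e_1,a,c]$ over the three
vectors $a=(z,y_0,1)$. We have $[e_1,a,c]=[e_1,b,c]-[e_1,b,a]$, where
$b\in\langle a,c\rangle$. So, writing $\mathbf 1$ for an indicator function, we obtain
\[
\mathbf 1_{w+y_1x=z_1}\,(\mathbf 1_{y=y_1}-\mathbf 1_{y=y_0}).
\]
Varying $z_1$ and $y_0$ gives $y^i(w+y_1x)^j$ for $i\le1$ and $j\le2$. Varying $y_1$
then shows that $W$ contains $y^iw$, $y^ixw$ and $y^iw^2$ for $i=0,1$.

(iii) Take $P=\langle b,a\rangle$, $v_0=b$, $c=e_1$. Here $\theta(E_{13})=0$, and
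$\det(e_1,a,\xi_0a)=y^2-z$. So $W$ contains $(y^2-xy-w)\,h(x,w)$ for every function $h$.

(iv) Take $P=\langle e_1,e_2\rangle$, $v_0=e_1$, $c=a$. Again $\theta(E_{13})=0$, and
$\det(a,b,\xi_0b)=x^2+w$. So $W$ contains $(x^2+w)\,g(y,z)$ for every function $g$.

Now compute mod $W$, using $x^3=x$, $y^3=y$, $w^3=w$. Put
\[
A=x^2w,\qquad B=xw^2,\qquad C=x^2w^2 .
\]
By (i), (ii) and (iii), $\mathcal F/W$ is spanned by $A,B,C,yA,yB,yC$. Taking $h=x^2$ in
(iii) gives $A\equiv0$. Taking $h=w,xw,A,B,C$ gives
\[
y^2w\equiv0,\quad y^2xw\equiv yA+B,\quad y^2A\equiv C,\quad
y^2B\equiv yC,\quad y^2C\equiv yB .
\]
As functions,
\begin{align*}
(x^2+w)yz&=yA+xy^2+yw^2+y^2xw,\\
(x^2+w)z^2&=w+2xyw+x^2y^2+C+2yB+y^2A .
\end{align*}
Therefore (iv) gives the following elements of $W$:
\[
\begin{array}{c||cccc}
g&yz&z^2&yz^2&y^2z^2\\ \hline
(x^2+w)g\equiv&2yA+B&2C+2yB&2B&C
\end{array}
\]
Hence $B\equiv C\equiv yA\equiv yB\equiv0$, and $\mathcal F/W$ is spanned by $yC$.
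\end{proof}

Theorems~\ref{p2} and~\ref{p3} complete the proof of Theorem~\ref{main}(2).

\section{Consequences}\label{conseq}

Let $p\in\{2,3\}$ and $N=1$. Let $\partial_r$ be the boundary of the Borel--Serre
compactification of $Y_r$. Until further notice, homology has coefficients in $\F_p$.
We use the exact sequence
\begin{equation}\label{les}
\cdots\to H_j(\partial_r)\to H_j(Y_r)\to H_j^{\BM}(Y_r)\to
H_{j-1}(\partial_r)\to\cdots .
\end{equation}

\begin{lemma}\label{boundary}
(1) $\dim H_*(\partial_r)=O(p^{(n^2-n)r})$.

(2) If $n=3$ and $j\ge2$, then $\varprojlim H_j(\partial_r)=0$.
\end{lemma}

\begin{proof}
There is a spectral sequence converging to $H_{a+b}(\partial_r)$, whose term $E^1_{a,b}$
is the sum of the groups $H_b(\Gamma_r\cap P)$ over the $\Gamma_r$-classes of rational
parabolic subgroups $P$ of corank $a+1$. Let $U$ be the unipotent radical of $P$. Let
$L$ and $L_r$ be the images of $\Gamma\cap P$ and $\Gamma_r\cap P$ in $P/U$.

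The group $L$ has a finite classifying space, and
$\dim H_*(\Gamma_r\cap U)\le2^{\dim U}$. So $\dim H_*(\Gamma_r\cap P)=O([L:L_r])$. There
are finitely many $\Gamma$-classes of parabolic subgroups, and the class of $P$ splits
into $[\Gamma:\Gamma_r]/[\Gamma\cap P:\Gamma_r\cap P]$ classes under $\Gamma_r$. It
therefore contributes $O([\Gamma:\Gamma_r]\,p^{-r\dim U})$. Since $\dim U\ge n-1$, this
proves (1).

The homology of $\Gamma_r\cap U$ in positive degrees dies in the inverse system. When
$n=3$, the group $L_r$ is trivial for $a=1$ and free for $a=0$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The number $b_\nu(r)=\dim H^{\BM}_{n-1}(Y_r)$ is the dimension of the coinvariants of
$M_n/pM_n$ at level $p^r$. By Theorem~\ref{main}(2) it is $O(p^{(n^2-1-c_n)r})$. For
$n\ge4$ we have $c_n\ge n-1$, so \eqref{les} and Lemma~\ref{boundary}(1) give the bound
on $b_{n-1}(r)$. This proves (2).

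For (3), use Theorem~\ref{known}(2). The terms with $a=0$ vanish because the modules are
torsion. The term $\Ext^1_\Lambda(M_n,\Lambda)$ vanishes because $c_n\ge2$. These include
all the terms with $a+b\le1$.

Now let $n=3$, so that $q_0=2$ and $l_0=1$. Write $\tH_j(\F_p)$ and $\tH^{\BM}_j(\F_p)$ for
the completed groups mod $p$, and keep the notation of the introduction for
$\Z_p$-coefficients. Put $X=M_3/pM_3$. By Theorem~\ref{known}(2),
$\tH_3(\F_p)=\operatorname{Hom}_\Omega(X,\Omega)=0$. Hence $\tH_j(\F_p)=0$ for $j\ge3$. By
\eqref{les} and Lemma~\ref{boundary}(2), also $\tH_j^{\BM}(\F_p)=0$ for $j\ge3$, and
$\tH_2(\F_p)$ embeds in $X$. The universal coefficient sequence and Nakayama's lemma now
show that $\tH_j=\tH_j^{\BM}=0$ for $j\ge3$, and that $\tH_2$ and $\tH_2^{\BM}$ have no
$p$-torsion. They also show that Lemma~\ref{boundary}(2) holds with $\Z_p$-coefficients,
so $\tH_2$ embeds in $M_3$.

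In degrees below $2$ the Borel--Moore groups vanish. Also $\tH_0=\Z_p$ has codimension $8$,
and $\tH_1=0$ and $\tH_1(\F_p)=0$ by the congruence subgroup property \cite{BMS}.

Since $\Gamma$ has cohomological dimension $3$, the $\tH_j$ are the homology of a complex
$C_3\to C_2\to C_1\to C_0$ of finitely generated projective $\Lambda$-modules. Its first
map is injective. If $\tH_2$ were zero, this complex would be a resolution of $\Z_p$, whose
projective dimension is $8$. So $\tH_2$ is a nonzero submodule of $C_2/C_3$. Over an
Auslander regular ring, a module of projective dimension at most $1$ has no nonzero
submodule of codimension at least $2$; see \cite{Ven}. Hence $\tH_2$ and $M_3$ have
codimension exactly $1$. This completes the conjecture for $n=3$.

The same argument with $C_\bullet/p$ shows that $X$ has codimension exactly $1$ over
$\Omega$. So $b_3(r)\asymp p^{7r}$. The Euler characteristic of $\Gamma_r$ is zero, which
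gives $b_2(r)=b_3(r)+b_1(r)-1$. Finally, $b_1(r)=O(p^{6r})$ by \eqref{les} and
Lemma~\ref{boundary}(1). Therefore $b_2(r)\asymp p^{7r}$.
\end{proof}

\end{document}
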